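\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\title[Irreducible actions on abelian groups]{Groups of finite Morley rank and Pr\"ufer $2$-rank at least two with an irreducible action on an abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a connected group $G$ of finite Morley rank act definably, faithfully and irreducibly on an elementary abelian $p$-group $V$, with $p$ odd. We prove that if $G$ has Pr\"ufer $2$-rank at least $2$, then $V$ is a finite dimensional vector space over a definable algebraically closed field and the action is linear. Nothing is assumed about the rank of $V$, the orbits of $G$, or the simple sections of $G$. It follows that the Cherlin--Zilber conjecture holds for the simple groups of Pr\"ufer $2$-rank at least $2$ that have such a module. This proves a conjecture of Borovik and Deloro outside Pr\"ufer $2$-rank $1$.
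\end{abstract}

\maketitle

\section{Introduction}

The basic question about an irreducible module of finite Morley rank is whether it is a vector space. In this paper we answer it for all groups of Pr\"ufer $2$-rank at least $2$. An action on a connected abelian group $V\neq0$ is called \emph{irreducible} if $0$ and $V$ are the only connected definable invariant subgroups.

\begin{theorem}\label{main}
Let $G$ be a connected group of finite Morley rank acting definably, faithfully and irreducibly on a connected elementary abelian $p$-group $V$, where $p$ is an odd prime. Assume that the Pr\"ufer $2$-rank of $G$ is at least $2$. Then $V$ is a finite dimensional vector space over a definable algebraically closed field $F$, and the subring of $\End V$ generated by $G$ is $\End_FV$. Moreover, $G$ is a central product of a group of scalars and of quasisimple algebraic groups over algebraically closed fields of characteristic $p$.
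\end{theorem}

The restriction on $V$ costs nothing. A torsion free irreducible module is linear by Loveys and Wagner \cite{lw}, and a $2$-torus acts trivially on an elementary abelian $2$-group.

In characteristic $p$, linearity was known when $G$ commutes with infinitely many definable endomorphisms (see \cite{dw}), when $G$ is algebraic \cite{borovik}, and when $\rk V\leqslant3$ \cite{deloro,bingo,frecon}. Berkman and Borovik \cite{bb,bbsolvable} treated generically $m$-transitive actions with $m\geqslant\rk V$. Their project is described in \cite{bbprimitive}. It is aimed at the Borovik--Cherlin conjecture on generically multiply transitive groups, which Karhum\"aki and Ramsey \cite{kr} have recently confirmed for actions definable in algebraically closed fields. In all this work on modules, the main difficulty is that no field is available at the outset. The general expectation is expressed by the following conjecture.

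\begin{conjecture}[{\cite[Conjecture 8]{bd}}]
A simple group of finite Morley rank which acts faithfully and definably on an abelian group of prime exponent $p>2$ is either of degenerate type or an algebraic group over an algebraically closed field of characteristic $p$.
\end{conjecture}

Groups of Pr\"ufer $2$-rank $0$ in this conjecture are of degenerate type. Theorem~\ref{main} deals with all the other ranks but one.

\begin{theorem}\label{simple}
The Conjecture holds for groups of Pr\"ufer $2$-rank at least $2$.
\end{theorem}

The case of Pr\"ufer $2$-rank $1$ is left open. For comparison, the classification programme bounds the Pr\"ufer $2$-rank of a \emph{minimal} counterexample to the Cherlin--Zilber conjecture by $2$; see \cite[Theorem 3]{bd}. Theorem~\ref{simple} includes rank $2$ and has no inductive hypothesis.

For generically multiply transitive actions, the hypothesis $m\geqslant\rk V$ can now be replaced, as far as linearity is concerned, by an absolute bound.

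\begin{theorem}\label{three}
Let a connected group of finite Morley rank act definably, faithfully, irreducibly and generically $3$-transitively on a connected elementary abelian $p$-group, with $p$ odd. Then the conclusion of Theorem~\ref{main} holds.
\end{theorem}

For $n\geqslant3$ the main theorem of \cite{bb} follows in a few lines; see Section~\ref{sec:cor}.

The proof of Theorem~\ref{main} builds a big cell in $G$ before any linear structure is known. Section~\ref{sec:tori} provides two substitutes for algebraic geometry. A polynomial identity which holds generically on a torus holds on all of it, and the weights of a torus lie on well defined rays of a real vector space. Both statements come from the count of points in multiplicative subgroups due to Wagner and Hrushovski \cite{wagner,hw}. The first excludes strongly embedded subgroups and shows that $G$ is generated by centralisers of subtori. The second provides positive and negative root subgroups. The use of enveloping rings and of finite subgroups of tori follows \cite{borovik}. The arguments with involutions owe much to \cite{bbc,bcgen}, and the final step imitates highest weight theory.

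Our general references are \cite{abc} and \cite{bn}.

\section{Useful Facts}

Throughout, $p$ is an odd prime. All groups and actions are definable in one structure of finite Morley rank, and generic elements are taken in a saturated extension. A \emph{module} is a connected elementary abelian $p$-group. Its endomorphisms are written on the left. A group is \emph{represented} if it acts faithfully on some module. We write $d(X)$ for the definable hull of $X$ and $E^\#$ for $E\setminus\{1\}$.

A \emph{torus} is a good torus, that is, a definable divisible abelian group in which each connected definable subgroup is the hull of its torsion. A \emph{subtorus} of a $2$-torus is always a $2$-torus, and its \emph{rank} and \emph{corank} refer to Pr\"ufer rank. When a $2$-torus $T$ is used to generate a subgroup, or when we speak of its weights, it stands for $d(T)$.

\begin{fact}\label{tori}
Let $H$ be a connected group of finite Morley rank.
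\begin{itemize}
\item[(a)] \cite{cherlin,ab} The maximal divisible abelian torsion subgroups of $H$ are conjugate. If $S$ is a divisible abelian torsion subgroup, then $C_H(S)$ is connected and equals $N_H^\circ(S)$.
\item[(b)] \cite{cherlin} A uniformly definable family of subgroups of a torus is finite.
\item[(c)] \cite[Theorem 3]{bc} If $\ell$ is a prime and $H$ has no non-trivial $\ell$-unipotent subgroup, then each $\ell$-element lies in an $\ell$-torus. Hence it lies in every maximal $\ell$-torus of its centraliser.
\end{itemize}
\end{fact}

A proper definable subgroup $M<H$ is \emph{strongly embedded} if it contains an involution and $M\cap M^g$ contains none for $g\notin M$.

\begin{fact}\label{sylow}
Let $H$ be a group of finite Morley rank with no non-trivial $2$-unipotent subgroup.
\begin{itemize}
\item[(a)] \cite{bn,pw} The Sylow $2$-subgroups of $H$ are conjugate, are finite extensions of maximal $2$-tori, and map onto Sylow $2$-subgroups in definable quotients.
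\item[(b)] \cite[Chapter 10]{bn} A proper definable subgroup of even order is strongly embedded if it contains a Sylow $2$-subgroup of $H$ and the centraliser of each of its involutions. If $H$ has a strongly embedded subgroup, all its involutions are conjugate.
\end{itemize}
\end{fact}

In particular, if such a group $H$ is connected of Pr\"ufer $2$-rank $1$, then a maximal $2$-torus has index at most $2$ in a Sylow $2$-subgroup. We also use without comment that an involution acting on a $2$-torus either inverts it or centralises a non-trivial subtorus.

A \emph{$K$-group} is a group whose infinite simple definable sections are algebraic over algebraically closed fields. This class is closed under definable sections, extensions and finite subdirect products.

\begin{fact}\label{Kgroups}
\begin{itemize}
\item[(a)] \cite[Chapter II]{abc} Modulo its connected solvable radical, a connected $K$-group is a central product of quasisimple algebraic groups. A quasisimple $K$-group is algebraic.
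\item[(b)] \cite{poizat,mustafin} If $F$ is a field of finite Morley rank and characteristic $p$, then every definable subgroup of $\GL_n(F)$ is a $K$-group.
\end{itemize}
\end{fact}

\begin{fact}[\cite{cr,stable}]\label{rings}
The Jacobson radical of a ring of finite Morley rank is nilpotent, and the quotient by it is a finite product of matrix rings over finite or algebraically closed fields.
\end{fact}

\begin{fact}[\cite{wagner,hw}]\label{count}
Let $F$ be an infinite field of finite Morley rank and characteristic $p$, and let $B\leqslant F^*$ be connected and definable. There are constants $\delta\geqslant0$ and $c>0$ such that
\[
c^{-1}p^{\delta k}\leqslant|B\cap\bF_{p^k}|\leqslant c\,p^{\delta k}\quad\text{for all }k\geqslant1.
\]
\end{fact}

The next two lemmas are routine.

\begin{lemma}\label{sections}
Let $H$ be a connected definable section of a represented group.
\begin{itemize}
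\item[(a)] The $p$-elements of $H$ have bounded order. For a prime $\ell\neq p$, every $\ell$-element lies in an $\ell$-torus.
\item[(b)] If $x\in H$ is not a $p$-element, then $d(x)$ contains an element of prime order different from $p$.
\item[(c)] Every connected nilpotent definable subgroup of $H$ is the central product of a torus and a $p$-unipotent group.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $H$ acts faithfully on a module $V$. Its $p$-elements satisfy $(x-1)^{\rk V}=0$ \cite[Section 3.2]{bb}. It has no $\ell$-unipotent subgroups, and its definable divisible abelian subgroups are tori \cite[Propositions I.8.5 and I.11.7]{abc}. Thus (a) follows from Fact~\ref{tori}(c), and each $d(x)$ is the product of a torus and a finite cyclic group, which gives (b). Both statements pass to quotients, since torsion lifts and hulls map onto hulls. Then (c) follows from the structure of nilpotent groups \cite[Theorem 6.8]{bn}.
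\end{proof}

\begin{lemma}\label{cover}
In a definable section of a represented group, let $S$ be a $2$-element or a $2$-torus normalising definable subgroups $N\trianglelefteq H$. Then $C^\circ_H(S)$ maps onto $C^\circ_{H/N}(S)$. In particular, if $H$ is connected, then $H=[H,S]C_H^\circ(S)$ and $[H,S,S]=[H,S]$.
\end{lemma}

\begin{proof}
Let $S=x$ be an element and put $H_1/N=C_{H/N}(x)$. By Fact~\ref{sylow}(a), the elements of $xN$ which have the same order as $x$ form finitely many $N$-classes. So $NC_{H_1}(x)$ has finite index in $H_1$. If $S$ is a $2$-torus, replace it by a finite subgroup with the same centralisers in $H$ and $H/N$, and treat the generators of that subgroup one at a time.
\end{proof}

\section{Definable actions of tori on elementary abelian $p$-groups}\label{sec:tori}

In this section $S$ is a represented torus. For $k\geqslant1$ we put
\[
S_{(k)}=\{x\in S: x^{p^k-1}=1\}.
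\]

\subsection{Weight spaces}

\begin{lemma}\label{weights}
If $S$ acts on a module $V$, then $V=C_V(S)\oplus V_1\oplus\dots\oplus V_r$. Here $V_j$ is a finite dimensional vector space over a definable algebraically closed field $F_j$, on which $S$ acts through a non-trivial character $\chi_j:S\to F_j^*$. The projections onto the summands and the fields $F_j$ lie in the ring generated by $S$. Consequently any definable group commuting with $S$ induces a $K$-group on $[V,S]=\bigoplus V_j$.
\end{lemma}

\begin{proof}
Maschke's Theorem, applied to a finite subgroup of $S$ with the same fixed points, gives $V=C_V(S)\oplus[V,S]$. By Zilber's Indecomposability Theorem, $[V,S]$ is finitely generated as an $S$-module, and the commutative ring induced on it by $S$ is definable. The $p$-th power map of this ring is additive, and it is surjective because $S$ is divisible. So the nilpotent radical is trivial, and the ring is a product of fields by Fact~\ref{rings}. None of them is finite, as $S$ is connected. The last statement is Fact~\ref{Kgroups}(b).
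\end{proof}

We call the $V_j$ the \emph{weight spaces} and the $\chi_j$ the \emph{weights} of $V$.

\begin{lemma}\label{growth}
There is $\delta(S)\geqslant0$ such that $|S_{(k)}|/p^{\delta(S)k}$ is bounded away from $0$ and $\infty$. If $S'<S$ is a proper connected definable subgroup, then $\delta(S')<\delta(S)$.
\end{lemma}

\begin{proof}
The number $|S_{(k)}|$ is multiplicative in short exact sequences of tori, and an isogeny changes it by a bounded factor. By Lemma~\ref{weights}, $S$ has a series whose factors are isogenous to subgroups of the groups $F_j^*$, so Fact~\ref{count} gives the first claim. If $\delta(S')=\delta(S)$, then $|(S/S')_{(k)}|$ is bounded. This is impossible, since $S/S'$ has infinitely many elements of order prime to $p$.
\end{proof}

\subsection{Generic identities}

The next proof uses the stabiliser argument familiar from \cite{hw}.

\begin{lemma}\label{large}
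Let $Z\subseteq S$ be definable. If there is $c$ such that $|Z\cap S_{(k)}|\geqslant k^{-c}|S_{(k)}|$ for all large $k$, then $Z$ is generic in $S$.
\end{lemma}

\begin{proof}
Take a non-principal ultrapower indexed by $k$. A definable subset $Y$ of the ultrapower of $S$ is given by a uniformly definable sequence $(Y_k)$. Call $Y$ \emph{large} if for some $c$ we have $|Y_k\cap S_{(k)}|\geqslant k^{-c}|S_{(k)}|$ for almost all $k$. Choose a large $Y$ of least rank and of degree $1$. It suffices to prove that $Y$ is generic. We have
\[
\sum_{x\in S_{(k)}}|Y_k\cap xY_k\cap S_{(k)}|=|Y_k\cap S_{(k)}|^2\geqslant k^{-2c}|S_{(k)}|^2.
\]
So a proportion at least $\frac12k^{-2c}$ of the terms are at least $\frac12k^{-2c}|S_{(k)}|$. For a sequence $x$ of such elements, $Y\cap xY$ is large, and hence has the same rank as $Y$. Therefore the definable subgroup $\{x:\rk(Y\cap xY)=\rk Y\}$ is large. By Fact~\ref{tori}(b) it is the ultrapower of a definable subgroup of $S$, and by Lemma~\ref{growth} that subgroup is $S$. Thus $Y$ is generic.
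\end{proof}

\begin{proposition}\label{closed}
Let $S$ act faithfully on a module $V$. Let $P(s)$ be an expression built from $s$, $s^{-1}$ and fixed elements of $\End V$ by addition and multiplication. Let $B$ be an additive subgroup of $\End V$ such that the set $Y=\{s\in S:P(s)\in B\}$ is definable. If $Y$ is generic in $S$, then $Y=S$.
\end{proposition}

\begin{proof}
Suppose that $P(s_0)\notin B$. Choose an $\bF_p$-linear form $\lambda$ on $\End V$ which kills $B$ but not $P(s_0)$, and define $\varphi:S_{(k)}\to\bF_p$ by $\varphi(x)=\lambda(P(s_0x))$. By Lemma~\ref{weights}, $S_{(k)}$ spans a subspace of $\End V$ of dimension at most $1+rk$, where $r$ is the number of weight spaces. The function $\varphi$ and all its translates are polynomials of bounded degree in the coordinates of $x$ and $x^{-1}$ in this subspace. Hence, for some constant $c$ and all large $k$, the translates span a space of dimension at most $k^c$.

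We finish as in the uncertainty principle of \cite{meshulam}. Choose a basis of this space consisting of translates. As $\varphi\neq0$, each point of $S_{(k)}$ is a non-zero of some translate, and so of some member of the basis. Thus $\varphi$ is non-zero on at least $k^{-c}|S_{(k)}|$ points. By Lemma~\ref{large}, $s_0^{-1}(S\setminus Y)$ is generic, a contradiction.
\end{proof}

\subsection{Rays}

A weight is defined only up to automorphisms of its field. We need a notion of direction which these automorphisms cannot reverse.

Fix a non-principal ultrafilter $\mathcal U$ on the set of primes $k$. The additive group $\Gamma=\prod_{\mathcal U}\bZ/k\bZ$ is a $\mathbb Q$-vector space of cardinality continuum which contains $\bZ$. Choose a basis containing $1$, and a homomorphism $\theta:\Gamma\to\bR_{>0}$ which sends $1$ to $p$ and the other basis elements to algebraically independent numbers. Since the polynomials $X^a-p$ are irreducible, the values of $\theta$ on a transversal of $\bZ$ in $\Gamma$ are linearly independent over $\mathbb Q$. So the subring $\Lambda\subset\bR$ generated by $\theta(\Gamma)$ is isomorphic to $\bZ[\Gamma]/([1]-p)$.

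Put
\[
\Xi(S)=\textstyle\prod_{\mathcal U}\operatorname{Hom}(S_{(k)},\bF_{p^k}^*),
\]
written additively. An element $(z_k)\in\Gamma$ acts on $\Xi(S)$ as multiplication by $(p^{z_k})$, and this makes $\Xi(S)$ a $\Lambda$-module. Define the real vector space
\[
\fa(S)=\Xi(S)\otimes_\Lambda\bR.
\]
A definable character $\chi:S\to F^*$, with $F$ of characteristic $p$, gives an element of $\Xi(S)$ which is well defined up to the action of $\Gamma$. Hence it gives an element of $\fa(S)$, well defined up to a positive factor.

\begin{proposition}\label{ray}
A non-trivial definable character $\chi$ has non-zero image in $\fa(S)$.
\end{proposition}

\begin{proof}
Otherwise $\chi$ is killed by a non-zero element of $\Lambda$. We may write this element as $\sum_{j=1}^sn_j[\gamma_j]$, with non-zero integers $n_j$ and with $\gamma_j\in\Gamma$ distinct modulo $\bZ$. Put $n=\sum|n_j|$. Work at a large prime $k$ in a suitable member of $\mathcal U$, and let $z_j$ be the $k$-th coordinate of $\gamma_j$. The order $g$ of the cyclic group $\chi(S_{(k)})$ divides both $p^k-1$ and $\sum n_jp^{z_j}$. By Lemma~\ref{growth}, $g\geqslant p^{\varepsilon k}$ for a fixed $\varepsilon>0$.

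Let $L=\lfloor k^{s/(s+1)}\rfloor$. By Minkowski's theorem there are integers $a,b_1,\dots,b_s$ with
\[
0<a\leqslant L,\qquad|b_j|\leqslant L,\qquad b_j\equiv az_j\pmod k.
\]
Choose $a'$ with $aa'\equiv1\pmod k$. Modulo $g$, the number $p^{a'}$ is a common root of $X^a-p$ and $h(X)=\sum n_jX^{b_j+L}$. So $g$ divides the resultant of these polynomials, which has absolute value at most $n^Lp^{2L}<g$. The resultant therefore vanishes, and $h(p^{1/a})=0$.

The numbers $p^{i/a}$ with $0\leqslant i<a$ are linearly independent over $\mathbb Q$. Hence the terms of $h(p^{1/a})$ whose exponents lie in one class modulo $a$ add up to zero. Comparing the two highest powers of $p$ in one such class, we find $j\neq j'$ with $b_j-b_{j'}=am$ and $|m|\leqslant\log_pn$. Then $z_j-z_{j'}\equiv m\pmod k$. There are finitely many possible triples $(j,j',m)$, so one of them occurs for almost all $k$. This gives $\gamma_j-\gamma_{j'}\in\bZ$, a contradiction.
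\end{proof}

The open half-line $\bR_{>0}\chi\subset\fa(S)$ is the \emph{ray} of $\chi$. For a connected definable subgroup $S'\leqslant S$, restriction induces a linear map $\fa(S)\to\fa(S')$. By Proposition~\ref{ray}, this map kills $\chi$ exactly when $\chi$ is trivial on $S'$. So the connected kernel of $\chi$ depends only on the line $\bR\chi$.

Now let $B$ be any $\bF_p[S]$-module, definable or not. For each $k$, consider the set of characters of $S_{(k)}$ which occur in $B\otimes\bF_{p^k}$. The image in $\fa(S)$ of the ultraproduct of these finite sets is the \emph{support} of $B$. The support of an element $b\in B$ is defined in the same way, from the characters for which $b$ has a non-zero component. We say that $B$ or $b$ is \emph{supported in} any set containing its support. The following rules are immediate from \L o\'s's theorem.
\begin{itemize}
\item A non-zero element has non-empty support. If it is fixed by $S$, its support is $\{0\}$.
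\item Equivariant homomorphisms do not increase supports. A finite sum of elements is supported in the union of their supports, and a module with a finite filtration is supported in the union of the supports of its factors.
\item Tensor products, and the values of equivariant biadditive maps, are supported in the sum of the two supports.
\item A weight space is supported in the ray of its weight.
\end{itemize}
We shall apply these rules to $\End V$, with $S$ acting by conjugation.

\section{Preliminary Results}

\subsection{Generation}

The upper central series of a connected group $H$ stabilises after finitely many steps. We denote its last term by $Z_\infty(H)$.

\begin{lemma}\label{se}
Let $H$ be a connected represented group, and let $\bar H$ be $H$ or $H/Z_\infty(H)$. If $\bar H$ contains a four-group, then it has no strongly embedded subgroup.
\end{lemma}

\begin{proof}
Let $M$ be strongly embedded, and take involutions $i\in M$ and $w\notin M$. We claim that $iw$ is a $p$-element. If not, $d(iw)$ contains an element $x$ of prime order $\ell\neq p$, which is inverted by $i$ and $w$. If $\ell=2$, then $x\in C(i)\leqslant M$ and $w\in C(x)\leqslant M$, which is false. So $\ell$ is odd. By Lemma~\ref{sections}(a) and Fact~\ref{tori}(a), $x$ centralises a maximal $2$-torus, and hence an involution $t$. The group $N=N_{\bar H}(\langle x\rangle)$ contains $i$ and $w$, so $N\cap M$ is strongly embedded in $N$. Thus $i$ and $t$ are conjugate in $N$. But $t$ centralises $x$ and $i$ does not. This proves the claim.

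Let $q$ be a power of $p$ which kills all $p$-elements of $\bar H$. Choose distinct commuting involutions $i,j\in M$, and a torus $S\leqslant H$ whose image contains an involution outside $M$. For generic $s\in S$ we have $j^s\notin M$, so $(ij^s)^q=1$ in $\bar H$. Lift $i$ and $j$ to $H$. For a suitable $n\geqslant0$, the last relation says that
\[
[(ij^s)^q,h_1,\dots,h_n]=1\quad\text{for all }h_1,\dots,h_n\in H.
\]
By Proposition~\ref{closed}, each of these equations also holds at $s=1$. Thus $(ij)^q=1$ in $\bar H$, although $ij$ is an involution.
\end{proof}

\begin{proposition}\label{generation}
Let $H$ be a connected represented group with maximal $2$-torus $T\neq1$. Then $H$ is generated by the centralisers of the subtori of corank $1$ in $T$.
\end{proposition}

\begin{proof}
Let $H$ be a counterexample of least rank, and let $K<H$ be the subgroup generated by these centralisers. Then $K$ is connected and contains $C_H(T)$. It also contains every proper connected definable subgroup which contains $T$.

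The group $Z=Z_\infty(H)$ centralises $T$, so $Z\leqslant K$. A $2$-torus in $Z$ is central in $H$. Hence the image $\bar T$ of $T$ in the centreless group $\bar H=H/Z$ has rank at least $2$. The subgroup $M=N_{\bar H}(\bar K)$ contains $N(\bar T)$, and so a Sylow $2$-subgroup. It is proper, since otherwise the Frattini Argument would give $\bar H=\bar KC(\bar T)=\bar K$.

If $t\in\bar T$ is an involution, then $C^\circ(t)$ is proper and so lies in $\bar K$. By the Frattini Argument, $C(t)\leqslant M$. The same therefore holds for every involution which lies in a $2$-torus of $M$. We show that every involution $t\in M$ does so.

Suppose first that $t$ centralises a non-trivial $2$-torus $S\leqslant M$, and take an involution $s\in S$. A maximal $2$-torus of $C(t)$ containing $S$ contains $t$ and lies in $C(s)\leqslant M$, as required.

In general we may assume that $t$ normalises $\bar T$, and by the previous paragraph that $t$ inverts $\bar T$. Then $t$ centralises a four-group $E\leqslant\bar T$. This group normalises a maximal $2$-torus $T'$ of $C(t)$, and some $e\in E^\#$ centralises a non-trivial subtorus $S$ of $T'$. Now $S\leqslant C(e)\leqslant M$ and $t$ centralises $S$, so the previous paragraph applies again.

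Thus $M$ is strongly embedded in $\bar H$, contrary to Lemma~\ref{se}.
\end{proof}

\subsection{Isolated involutions}

The following is a variant of the covariant map argument of \cite{bbc}.

\begin{lemma}\label{isolated}
In a represented group, let a four-group $\langle t,e\rangle$ normalise a connected definable subgroup $H$. Assume that $t$ commutes with no other element of $t^H$. Then
\[
H=C_H^\circ(t)\,C_H^\circ(te)\,C_H^\circ(e).
\]
\end{lemma}

\begin{proof}
Put $I=t^H$ and take $v,w\in I$. The coset $v\,d(vw)$ lies in $I$, so $d(vw)$ has no involution and is uniquely $2$-divisible. Let $y\in d(vw)$ be the square root of $vw$. Then $v^y=w$, and $vy$ is an element of $I$ which interchanges $v$ and $w$. It is the only one: if $m\in I$ interchanges them, then $(vm)^2=vw$ and $d(vm)=d(vw)$.

For $g\in H$, let $y$ be this square root of $tt^g$. The map $g\mapsto gy^{-1}$ sends $H$ onto $C_H(t)$ and commutes with left multiplication by $C_H(t)$. Its fibres have constant rank, so $C_H(t)$ is connected.

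For $w\in I$, let $\mu(w)\in I$ be the element which interchanges $w$ and $w^e$. By uniqueness, $\mu$ is a $C_H(e)$-equivariant map from $I$ onto $I_e=I\cap C(e)$. The square roots above show that $C_H(e)$ is transitive on $I_e$. So the fibres of $\mu$ have constant rank, $I_e$ has degree $1$, and $I_e=t^{C_H^\circ(e)}$. By symmetry $I_{te}=t^{C_H^\circ(te)}$. Finally $\mu^{-1}(t)=I_{te}$. Hence $I=t^{C_H^\circ(te)C_H^\circ(e)}$, and the lemma follows.
\end{proof}

\subsection{A configuration of Pr\"ufer rank two}

\begin{proposition}\label{star}
Let $H$ be a connected group acting faithfully on a module $V$, with maximal $2$-torus $T=T_1\times T_2$, where $T_1$ and $T_2$ have rank $1$. Assume that
\begin{itemize}
\item[(i)] $T_2$ centralises $[V,T_1]$;
\item[(ii)] $C_H(S)=C_H(T)$ for every subtorus $S\neq T_1,T_2$ of rank $1$.
\end{itemize}
Put $L_1=\langle T_1^{C_H(T_2)}\rangle$ and $L_2=\langle T_2^{C_H(T_1)}\rangle$. Then $[L_1,L_2]=1$. Moreover, $L_2$ centralises $[V,L_1]$, and $L_1$ centralises $[V,L_2]$.
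\end{proposition}

\begin{proof}
The hypotheses are symmetric in $T_1$ and $T_2$, and they pass to connected definable subgroups containing $T$. The group $L_1$ centralises $[V,T_2]$, because $T_1$ does. In particular, $T_1$ is a maximal $2$-torus of $L_1$, and $T_2$ centralises $[V,L_1]$. So the second assertion follows from the first, which we prove by induction on $\rk H+\rk V$.

Let $i_1\in T_1$ and $i_2\in T_2$ be the involutions, and put $z=i_1i_2$ and $E=\langle i_1,i_2\rangle$. We have $[V,z]=[V,i_1]\oplus[V,i_2]$, so $z$ is conjugate neither to $i_1$ nor to $i_2$. By Proposition~\ref{generation}, $H=\langle C(T_1),C(T_2)\rangle$, where $C(T_2)=L_1C(T)$ and $C(T_1)=L_2C(T)$. The same proposition, applied to $C^\circ(z)$, gives
\begin{equation}\label{eq:z}
C^\circ(z)\leqslant C(E).
\end{equation}

\emph{Step 1: reductions.} Suppose that $i_1$ is central in $H$. Then $L_2$ acts trivially on the $H$-invariant summand $[V,i_1]$. On the other summand $C_V(i_1)$, either $T_1$ and $L_1$ act trivially, or the induction hypothesis applies by Lemma~\ref{cover}. In both cases we are done.

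So we may assume that $C^\circ(i_1)$ and $C^\circ(i_2)$ are proper. The induction hypothesis for these subgroups gives
\[
L_2\trianglelefteq C^\circ(i_1),\qquad L_1\trianglelefteq C^\circ(i_2).
\]
Put $N=[C^\circ(i_1),i_2]$. By Lemma~\ref{cover}, $N=[L_2,i_2]=[N,i_2]$.

It suffices to prove that $L_1$ normalises $N$. Indeed, $N$ is then normal in $H$. It is centralised by $T_1$, and so by $L_1$. Hence $L_2=NC^\circ_{L_2}(i_2)$ normalises $L_1$. Since $T_2$ centralises $L_1$, so does $L_2$.

\emph{Step 2: the case in which $i_1$ commutes with a $C^\circ(i_2)$-conjugate $j\neq i_1$.} By Lemma~\ref{cover}, $j=i_1^x$ for some $x\in L_1$. The involution $j$ centralises $T_2$ and $i_1$, so it normalises $L_2$. Conjugating by $x$, we see that $C^\circ(ji_2)\leqslant C(i_2)$ and that $j$ is not conjugate to $ji_2$.

We claim that $j$ commutes with no other element of $j^{L_2}$. Otherwise there is an involution $s\in C_{L_2}(j)$ with $js\in j^{L_2}$. After conjugation in $C_{L_2}(j)$, we may assume that $s$ normalises $T_2$, and so commutes with $i_2$. We have $s\neq i_2$. Choose a maximal $2$-torus $T'$ of $C_{L_2}(s)$ normalised by $\langle j,i_2\rangle$. It has rank $1$ and contains $s$, so it does not contain $i_2$, and therefore $i_2$ inverts it. Since $C^\circ(ji_2)\leqslant C(i_2)$, the involution $ji_2$ also inverts $T'$. Thus $j$ centralises $T'$. Now $T'$ and $T_2$ are conjugate in $C_{L_2}(j)$, so $js$ is conjugate to $ji_2$. This contradiction proves the claim.

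Lemma~\ref{isolated}, with $t=j$ and $e=i_2$, gives $L_2=C^\circ_{L_2}(i_2)C^\circ_{L_2}(j)$. Hence $N\leqslant C^\circ(j)$, and
\[
N=[N,i_2]\leqslant[C^\circ(j),i_2]=N^x.
\]
So $x$ lies in $M=N_{L_1}(N)$. The group $M$ also contains $C_{L_1}(i_1)$, and hence a Sylow $2$-subgroup of $L_1$. After conjugation in $C_{L_1}(i_1)$, this Sylow subgroup is $T_1\langle j\rangle$. Each of its involutions is $T_1$-conjugate to $i_1$ or to $j$. So all involutions of $M$ are conjugate to $i_1$ in $M$. If $M$ were proper in $L_1$, it would be strongly embedded, contrary to Lemma~\ref{se}. Thus $L_1$ normalises $N$.

\emph{Step 3: the remaining case.} By symmetry we may assume that $i_1$ commutes with no other $C^\circ(i_2)$-conjugate, and $i_2$ with no other $C^\circ(i_1)$-conjugate. We first prove:
\begin{itemize}
\item[$(*)$] if an involution $e$ commutes with $z$ and lies in a $2$-torus together with some $t\in E^\#$, then $e\in E$.
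\end{itemize}
We have $e\in E^c$ for some $c\in C^\circ(t)$. If $t=z$, then $E^c=E$ by \eqref{eq:z}. If $t=i_2$, then $e$ centralises $E=\langle z,i_2\rangle$, and $e$ is one of $i_2$, $i_1^c$, $i_1^ci_2$. In the last two cases $i_1^c$ commutes with $i_1$, so it equals $i_1$. The case $t=i_1$ is similar, and $(*)$ follows.

Let $z'$ be a conjugate of $z$ which commutes with $z$. After conjugation in $C^\circ(z)$, we may assume that $z'$ normalises $T$. If $z'$ centralises a non-trivial subtorus of $T$, then it lies in a $2$-torus together with that subtorus, and $z'\in E$ by $(*)$.

Otherwise $z'$ inverts $T$ and centralises $E$. Then $E$ normalises a maximal $2$-torus $T'$ of $C(z')$, and some $e\in E^\#$ centralises a non-trivial subtorus of $T'$. The pair $(T',z')$ is conjugate to $(T,z)$, and $(*)$ for that pair gives $e\in T'$. Now $z'$ and $e$ lie in one $2$-torus, so again $z'\in E$ by $(*)$.

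In both cases $z'=z$. By Lemma~\ref{isolated} and \eqref{eq:z}, $H=C^\circ(i_2)C^\circ(i_1)$. Therefore $N=[H,i_2]$ is normal in $H$.
\end{proof}

\subsection{Root subgroups}

In this subsection $T$ is a maximal $2$-torus of a connected represented group, and $H=H_1/H_2$ is a connected definable section of that group with $T\leqslant H_1$. Rays are taken in $\fa(T)$.

\begin{definition}
A \emph{root subgroup of ray $\rho$} in $H$ is a non-trivial $T$-invariant $p$-unipotent subgroup $X$ such that $X/X'X^p$ is a sum of weight spaces of ray $\rho$.
\end{definition}

\begin{lemma}\label{root}
Let $X$ be a root subgroup of ray $\rho$.
\begin{itemize}
\item[(a)] If $X\rtimes d(T)$ acts definably on an elementary abelian $p$-group $B$, then $x-1\in\End B$ is supported in $\rho$ for each $x\in X$.
\item[(b)] A subtorus $S\leqslant T$ centralises $X$ if $\rho$ restricts to $0$ in $\fa(S)$. Otherwise $X=[X,S]$. Some subtorus of corank $1$, depending only on $\pm\rho$, centralises $X$.
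\end{itemize}
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $\bF_p[X]$. Then $I/I^2\simeq X/X'X^p$, and $I^j/I^{j+1}$ is a quotient of the $j$-th tensor power of this module. Since $I$ acts nilpotently on $B$, we get (a).

No proper subgroup of $X$ supplements $X'X^p$. So the first two statements of (b) follow from Lemma~\ref{cover}. The last holds because the multiplicative group of a field has Pr\"ufer $2$-rank at most $1$.
\end{proof}

\begin{lemma}\label{Kroot}
Assume that $\langle T^H\rangle$ is a $K$-group.
\begin{itemize}
\item[(a)] The group $H$ is generated by $C_H(T)$ and its root subgroups, and these have finitely many rays.
\item[(b)] If no two of these rays are opposite, then $[H,T]$ is $p$-unipotent.
\item[(c)] Suppose that each of these rays is $\rho$ or $-\rho$. Let $U_\pm$ be generated by the root subgroups of ray $\pm\rho$. Then $U_-C_H(T)U_+$ is generic in $H$.
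\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{cover} we may assume that $H=\langle T^H\rangle$.

Let $B\geqslant T$ be a connected solvable definable subgroup. Then $Y=[B,T]$ is nilpotent and $Y=[Y,T]$, so $Y$ is $p$-unipotent by Lemma~\ref{sections}(c). It has a $T$-invariant central series in which each factor $Y_j/Y_{j+1}$ is either centralised by $T$ or a single weight space. A factor of the first kind is covered by $C_{Y_j}(T)$.

For a factor of ray $\sigma$, choose a minimal connected definable $T$-invariant subgroup $X\leqslant Y_j$ which covers it. The sum of the weight spaces of ray $\sigma$ in $X/X'X^p$ already maps onto $Y_j/Y_{j+1}$. By minimality this sum is all of $X/X'X^p$, so $X$ is a root subgroup. Thus $B$ is generated by $C_B(T)$ and root subgroups.

If only the rays $\pm\rho$ occur, then induction along the central series gives
\begin{equation}\label{eq:solv}
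B=U_-(B)\,C_B(T)\,U_+(B),
\end{equation}
where $U_\pm(B)$ is generated by the root subgroups of $B$ of ray $\pm\rho$.

Now let $R$ be the connected solvable radical of $H$. The quotient $H/R$ is a central product of quasisimple algebraic groups, of characteristic $p$ by Lemma~\ref{sections}(c). The image of $T$ lies in a maximal algebraic torus. Let $B^+$ and $B^-$ be the preimages of two opposite Borel subgroups containing that torus. Then $B^-B^+$ is generic in $H$, which gives the generation statement in (a). By the Jordan--H\"older theorem, the ray of a root subgroup is that of a weight on a factor of $R$, or that of the restriction to $T$ of an algebraic root. This completes (a).

If $H\neq R$, then some pair of opposite algebraic roots is non-trivial on $T$, and it gives root subgroups with opposite rays. This proves (b).

In (c), a subtorus of corank $1$ is central in $H$ by (a) and Lemma~\ref{root}(b). If $H=R$, use \eqref{eq:solv}. Otherwise $H/R$ has Pr\"ufer $2$-rank $1$, so it is of type $A_1$. We label $B^\pm$ so that the root group of $B^\pm/R$ has ray $\pm\rho$. Then $U_+(B^-)\leqslant R$ and $C_{B^-}(T)\leqslant B^+$. By \eqref{eq:solv},
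\[
B^-B^+=U_-(B^-)B^+\subseteq U_-C_H(T)U_+.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

From now on, $G$ and $V$ are as in Theorem~\ref{main}. Fix a maximal $2$-torus $T$ of $G$, and put $G_0=C_G(T)$ and $V_0=C_V(T)$. We denote the subtori of corank $1$ in $T$ by $T_\alpha,T_\beta,\dots$. They are non-trivial, and $T=T_\alpha T_\beta$ whenever $\alpha\neq\beta$. Put
\[
G_\alpha=C_G(T_\alpha),\qquad V_\alpha=C_V(T_\alpha),\qquad L_\alpha=\langle T^{G_\alpha}\rangle.
\]
Then $G_\alpha=L_\alpha G_0$, and the groups $G_\alpha$ generate $G$ by Proposition~\ref{generation}.

\subsection{The groups $L_\alpha$ are $K$-groups}

Let $M_\alpha$ be the least definable normal subgroup of $L_\alpha$ such that $L_\alpha/M_\alpha$ is a $K$-group. It is normal in $G_\alpha$, and none of its non-trivial definable quotients is a $K$-group. In particular it is connected and perfect. By Lemma~\ref{weights} it centralises $[V,T_\alpha]$, so
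\[
[V,M_\alpha]\leqslant V_\alpha.
\]
Our aim is to show that $M_\alpha$ is normal in $G$.

\begin{lemma}\label{MT}
We have $M_\alpha=[M_\alpha,T]$.
\end{lemma}

\begin{proof}
Otherwise $T$ centralises an infinite simple definable quotient $M_\alpha/N$. There are only finitely many definable normal subgroups of $M_\alpha$ with an infinite simple quotient, so the connected group $G_\alpha$ normalises $N$. Then $L_\alpha=\langle T^{G_\alpha}\rangle$ centralises $M_\alpha/N$. This is absurd, because $M_\alpha\leqslant L_\alpha$.
\end{proof}

\begin{lemma}\label{normalise}
Let $N\trianglelefteq X$ be connected definable $T$-invariant subgroups of $G$ such that $X/N$ is a root subgroup of $XT/N$ not centralised by $T_\alpha$. Assume that $N$ centralises $[V,M_\alpha]$ and that $M_\alpha$ centralises $[V,N]$. Then $X$ normalises $M_\alpha$.
\end{lemma}

\begin{proof}
Write $M=M_\alpha$. In this proof supports are taken in $\fa(T_\alpha)$, and $\rho$ is the restriction to $T_\alpha$ of the ray of $X/N$. Let $e$ be the projection of $V$ onto $V_\alpha$ along $[V,T_\alpha]$.

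The span $\fm$ of $M-1$ in $\End V$ is closed under multiplication. Each $m\in\fm$ satisfies $m=eme$ and may be viewed as a $T_\alpha$-equivariant map $V/[V,N]\to C_V(N)$. The group $X$ acts on both of these groups through $X/N$. Let $\fn$ be the span of the elements
\[
(y-1)m,\qquad m(y-1),\qquad(y-1)m(y'-1)\qquad(m\in\fm,\ y,y'\in X).
\]
By Lemma~\ref{root}(a), each element of $\fn$ is supported in $\rho$. So $T_\alpha$ fixes no non-zero element of $\fn$, and $e\fn e=0$. In particular
\[
m(y-1)m'=0\qquad(m,m'\in\fm,\ y\in X).
\]
It follows that $\fm+\fn$ is closed under multiplication, that $\fn$ is an ideal in it, and that $\fn^3=0$.

Consider the connected definable group $J=\langle M^X\rangle$. We have $x^y\in x+\fn$ for $x\in M$ and $y\in X$. Hence $J=O\rtimes M$, where $O=J\cap(1+\fn)$ is the kernel of the definable homomorphism $g\mapsto ege+1-e$. The group $O$ is $p$-unipotent, and $C_O(T_\alpha)=1$.

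Take a central series of $O$ whose factors are modules invariant under $MT_\alpha$. By Lemma~\ref{cover}, $T_\alpha$ has no non-zero fixed points on these factors. By Lemma~\ref{weights}, $M$ induces a $K$-group on each of them, and so acts trivially. Being perfect, $M$ centralises $O$. Thus $M$ is the last term of the derived series of $J$, and $X$ normalises it.
\end{proof}

\begin{lemma}\label{commute}
If $\alpha\neq\beta$, then $M_\beta$ centralises $[V,M_\alpha]$. Consequently $[M_\alpha,M_\beta]=1$.
\end{lemma}

\begin{proof}
We may assume that both groups are non-trivial. Put
\[
J=\langle M_\alpha,M_\beta\rangle,\qquad H=JT,\qquad W=[V,M_\alpha]+[V,M_\beta]\leqslant V_\alpha+V_\beta.
\]
We shall apply Proposition~\ref{star} to the group induced by $H$ on $W$.

Since $M_\alpha$ is perfect, $[W,M_\alpha]=[V,M_\alpha]$. By Lemma~\ref{MT}, $T$ acts non-trivially on this subgroup, while $T_\alpha$ acts trivially. The same holds for $\beta$. So the images $T_1$ of $T_\beta$ and $T_2$ of $T_\alpha$ have rank $1$, the image of $T$ is $T_1\times T_2$, and $T_2$ centralises $[W,T_1]\leqslant V_\alpha$. This is hypothesis (i).

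For (ii), take $\gamma\neq\alpha,\beta$ and put $Y=[C_H(T_\gamma),T]\leqslant J$. By Lemma~\ref{cover} it is enough to prove that $Y$ centralises $W$. The group $J$ centralises $[V_\gamma,T]$, which lies in $[V,T_\alpha]\cap[V,T_\beta]$. Also $[V_\gamma,Y]\leqslant W\cap V_\gamma\leqslant V_0$. So $V_0$ is $Y$-invariant, and $Y=[Y,T]$ centralises it. Hence $Y$ centralises $V_\gamma$ and is faithful on $[V,T_\gamma]$.

By Lemma~\ref{weights}, $YT$ is a $K$-group. It is therefore generated by $C_{YT}(T)$ and root subgroups $X$. Each such $X$ is centralised by $T_\gamma$, so $X=[X,T_\alpha]=[X,T_\beta]$. By Lemma~\ref{normalise} with $N=1$, the group $X$ leaves $[V,M_\alpha]$ invariant. As $T_\alpha$ acts trivially there, so does $X$. Likewise $X$ centralises $[V,M_\beta]$. Thus $T$ is central in the group induced by $YT$ on $W$, and $Y=[Y,T]$ centralises $W$.

In the notation of Proposition~\ref{star}, the images of $M_\alpha=[M_\alpha,T_\beta]$ and $M_\beta=[M_\beta,T_\alpha]$ lie in $L_1$ and $L_2$ respectively. So $M_\beta$ centralises $[W,M_\alpha]=[V,M_\alpha]$, and symmetrically. This means that $(x-1)(y-1)=(y-1)(x-1)=0$ for all $x\in M_\alpha$ and $y\in M_\beta$.
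\end{proof}

\begin{proposition}\label{LK}
Each $L_\alpha$ is a $K$-group.
\end{proposition}

\begin{proof}
Let $\beta\neq\alpha$. By Lemmas~\ref{Kroot}(a) and \ref{cover}, $G_\beta$ is generated by $G_0$, $M_\beta$ and the preimages $X$ of the root subgroups of $L_\beta/M_\beta$. These root subgroups are centralised by $T_\beta$, and hence not by $T_\alpha$. By Lemma~\ref{commute}, we may apply Lemma~\ref{normalise} with $N=M_\beta$. So each $X$ normalises $M_\alpha$, and therefore $G_\beta$ does.

Since $G_\alpha$ also normalises $M_\alpha$, we have $M_\alpha\trianglelefteq G$. Then $[V,M_\alpha]$ is $G$-invariant and lies in $V_\alpha\neq V$. By irreducibility it is zero, so $M_\alpha=1$.
\end{proof}

\subsection{The big cell}

Let $\Phi\subset\fa(T)$ be the set of rays of root subgroups of $G$. For a ray $\rho$, let $U_\rho$ be the group generated by the root subgroups of ray $\rho$; it is trivial if $\rho\notin\Phi$.

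Each root subgroup lies in some $L_\alpha$. The subgroups $C_{d(T)}(g)$, for $g\in G$, form a finite family by Fact~\ref{tori}(b). So $G_\alpha\neq G_0$ for only finitely many $\alpha$. By Lemma~\ref{Kroot}(a), $\Phi$ is finite.

\begin{lemma}\label{cone}
Let $Y\leqslant G$ be connected, definable and $T$-invariant. Then $Y$ is generated by $C_Y(T)$ and root subgroups. If all elements of $Y-1$ are supported in a set $C$ with $0\notin C$, then $Y$ is generated by root subgroups whose rays meet $C$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{generation} to $YT$, and then Proposition~\ref{LK} and Lemma~\ref{Kroot}(a) to the groups $C_{YT}(T_\alpha)$. This gives the first statement. The second follows from Lemma~\ref{root}(a), because non-zero endomorphisms have non-empty support.
\end{proof}

For a linear form $f$ on $\fa(T)$, define
\[
Q_f=\langle U_\rho: f(\rho)>0\rangle.
\]
All elements of $Q_f-1$ are supported in $\{f>0\}$. If $Y\geqslant T$ is a subgroup whose elements are supported in $\{f\geqslant0\}$, then the same is true of $\langle Q_f^Y\rangle-1$, and Lemma~\ref{cone} shows that $Y$ normalises $Q_f$. In particular, $Q_f$ is normalised by $G_0$ and by every $U_\rho$ with $f(\rho)\geqslant0$.

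\begin{lemma}\label{unipotent}
The group $Q_f$ is $p$-unipotent.
\end{lemma}

\begin{proof}
Each $U_\rho$ lies in some $L_\alpha$, and all its root subgroups have ray $\rho$. So it is $p$-unipotent by Lemma~\ref{Kroot}(b).

Let $\Psi$ be a set of rays in $\Phi$ on which $f$ is positive, and which contains every ray of $\Phi$ in the convex cone that it spans. We show by induction on $|\Psi|$ that $Q_\Psi=\langle U_\rho:\rho\in\Psi\rangle$ is solvable. Let $\rho$ be an extreme ray of the cone, and put $\Psi'=\Psi\setminus\{\rho\}$. For $y$ in the normal closure of $Q_{\Psi'}$ in $Q_\Psi$, the element $y-1$ is supported in the complement of $\rho\cup\{0\}$ in the cone. By Lemma~\ref{cone}, this normal closure is $Q_{\Psi'}$. So $Q_\Psi=Q_{\Psi'}U_\rho$ is solvable.

Thus $Q_fT$ is solvable, and $Q_f=[Q_f,T]$ is $p$-unipotent by Lemma~\ref{Kroot}(b).
\end{proof}

Call $f$ \emph{regular} if it vanishes on no ray of $\Phi$.

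\begin{proposition}\label{cell}
If $f$ is regular, then $\Omega_f=Q_{-f}G_0Q_f$ is generic in $G$.
\end{proposition}

\begin{proof}
The set $\Omega_f$ is a product of two connected groups, so it has a unique generic type. It depends only on the chamber containing $f$, for the arrangement of hyperplanes defined by $\Phi$ in the dual of the finite dimensional span of $\Phi$.

Let $f$ and $f'$ lie in adjacent chambers. Take $f_0$ on their common wall which kills no rays of $\Phi$ other than $\pm\rho$, where $f(\rho)>0>f'(\rho)$. The group $H_\rho=\langle G_0,U_\rho,U_{-\rho}\rangle$ normalises $Q_{f_0}$ and $Q_{-f_0}$. It lies in some $G_\alpha$, and its elements are supported in the line $\bR\rho$. By Lemma~\ref{Kroot}(c), both $U_{-\rho}G_0U_\rho$ and $U_\rho G_0U_{-\rho}$ are generic in $H_\rho$. We have
\[
\Omega_f=Q_{-f_0}\,U_{-\rho}G_0U_\rho\,Q_{f_0},\qquad\Omega_{f'}=Q_{-f_0}\,U_\rho G_0U_{-\rho}\,Q_{f_0}.
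\]
The multiplication map from $Q_{-f_0}H_\rho\times H_\rho Q_{f_0}$ onto $Q_{-f_0}H_\rho Q_{f_0}$ has fibres of constant rank. So both $\Omega_f$ and $\Omega_{f'}$ are generic in $Q_{-f_0}H_\rho Q_{f_0}$, a set of degree $1$ which is invariant under left multiplication by $H_\rho$.

Any two chambers are joined by a sequence of adjacent ones, and each hyperplane is a wall of some chamber. Hence the generic type of $\Omega_f$ does not depend on $f$, and it is fixed under left translation by $G_0$ and by every $U_\rho$. These groups generate $G$ by Lemma~\ref{cone}. So this type is the generic type of $G$.
\end{proof}

\subsection{The final step: the enveloping ring}

Let $R$ be the subring of $\End V$ generated by $G$. Choose a regular $f$ which is positive on at least one weight of $V$. Let $V_+$ be the sum of the weight spaces on whose rays $f$ is positive, and let $V_-$ be the sum of $V_0$ and the remaining weight spaces. A comparison of supports shows that $Q_f$ leaves $V_+$ invariant and $Q_{-f}$ leaves $V_-$ invariant. By Lemma~\ref{unipotent}, the $G_0$-modules
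\[
A=C^\circ_{V_+}(Q_f),\qquad A'=V/(V_-+[V,Q_{-f}])
\]
are non-zero. Let $\iota:A\to V$ and $\pi:V\to A'$ be the natural maps.

\begin{lemma}\label{corner}
For every $r\in R$, the map $\pi r\iota:A\to A'$ commutes with $d(T)$.
\end{lemma}

\begin{proof}
The endomorphisms $r$ of $V$ with this property form an additive group $B$, which is invariant under left multiplication by $G_0$. If $g=u^-cu^+$ with $u^\pm\in Q_{\pm f}$ and $c\in G_0$, then $\pi g\iota=\pi c\iota$. So $\Omega_f\subseteq B$, and by Proposition~\ref{cell} the definable set $Y=G\setminus B$ is not generic.

Suppose that $Y\neq\emptyset$, and let $S$ be a conjugate of $d(T)$. For $g\in Y$, Proposition~\ref{closed} with $P(s)=sg$ shows that $sg\in Y$ for generic $s\in S$. Hence a generic element of $S$ translates each of the finitely many types of maximal rank in $Y$ to another such type. As $S$ is connected, it fixes each of them. So does $G_0$, which is connected and leaves $Y$ invariant. But $G=G_0\langle T^G\rangle$, so these types are generic in $G$, a contradiction. Thus $G\subseteq B$, and $R\subseteq B$.
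\end{proof}

Since $A=[A,T]$, it is generated as a $d(T)$-module by finitely many elements $a_i$. By irreducibility, $V=\sum_jh_jA$ for finitely many $h_j\in G$. Let $v\in V^n$ be the tuple formed by all the elements $h_ja_i$.

Suppose that $r\in R$ and $rv=0$. For each $g\in G$ and each $j$, the map $\pi grh_j\iota$ commutes with $d(T)$ and kills every $a_i$, so it is zero. Hence the $G$-submodule generated by $rV$ lies in $\ker\pi\neq V$. This submodule is connected and definable, so $r=0$.

Therefore $r\mapsto rv$ is a bijection from $R$ onto $\bF_pv+[v,G]$. By Zilber's Indecomposability Theorem, $[v,G]$ is definable, and each of its elements is a sum of boundedly many elements $(g-1)v$. It follows that $R$ is a definable ring, acting definably on $V$.

Now we use Fact~\ref{rings}. The radical of $R$ is nilpotent, so it kills $V$ by irreducibility and is zero. For the same reason $R$ has no non-trivial central idempotents. Thus $R$ is a matrix ring over a definable field $F$, which is infinite and hence algebraically closed. By irreducibility $V$ is the natural $R$-module, and $R=\End_FV$.

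By Fact~\ref{Kgroups}(b), $G$ is a $K$-group. It has no non-trivial normal $p$-unipotent subgroup, again by irreducibility. So its connected solvable radical is a torus, which is central and therefore consists of scalars. The description of $G$ now follows from Fact~\ref{Kgroups}(a) and Lemma~\ref{sections}(c). This completes the proof of Theorem~\ref{main}.\qed

\subsection{Consequences}\label{sec:cor}

\begin{proof}[Proof of Theorem \ref{simple}]
Let the simple group $G$ act faithfully on an abelian group $V$ of exponent $p$. It centralises $V/V^\circ$. Since $G$ is not nilpotent, it acts non-trivially, and hence faithfully, on some irreducible section of $V^\circ$. Apply Theorem~\ref{main} to that section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
The generic orbit on $V^3$ is unique, so it is invariant under changes of sign in the coordinates. As in \cite[Lemma 5.1]{bb}, it follows that $G$ has a definable section isomorphic to $(\bZ/2\bZ)^3$. By Fact~\ref{sylow}(a), this group is a section of a Sylow $2$-subgroup. If the Pr\"ufer $2$-rank of $G$ were at most $1$, every finite $2$-subgroup would have a cyclic subgroup of index at most $2$, and this would be impossible. So Theorem~\ref{main} applies.
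\end{proof}

Finally, we recover the main theorem of \cite{bb} for $n\geqslant3$. Let a connected group $G$ act faithfully and generically $m$-transitively on a module $V$ of rank $n$, where $m\geqslant n\geqslant3$. An irreducible quotient of $V$ is again generically $m$-transitive, so it is a vector space $F^d$ by Theorem~\ref{three}, and generic $m$-transitivity forces $d\geqslant m$. Hence $d=m=n$, $\rk F=1$, and $V$ itself is irreducible. The group $G\leqslant\GL_n(F)$ then has rank $n^2$, so it equals $\GL_n(F)$.

\begin{thebibliography}{99}

\bibitem{abc} T. Alt\i nel, A. V. Borovik and G. Cherlin, \emph{Simple Groups of Finite Morley Rank}, Math. Surveys Monogr. 145, Amer. Math. Soc., 2008.

\bibitem{ab} T. Alt\i nel and J. Burdges, On analogies between algebraic groups and groups of finite Morley rank, \emph{J. London Math. Soc.} 78 (2008).

\bibitem{bb} A. Berkman and A. Borovik, Groups of finite Morley rank with a generically multiply transitive action on an abelian group, arXiv:2107.09997.

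\bibitem{bbsolvable} A. Berkman and A. Borovik, Groups acting generically multiply transitively on solvable groups, arXiv:2402.06987.

\bibitem{bbprimitive} A. Berkman and A. Borovik, Primitive permutation groups of finite Morley rank and affine type, arXiv:2405.07307.

\bibitem{borovik} A. Borovik, Finite group actions on abelian groups of finite Morley rank, arXiv:2008.00604.

\bibitem{bbc} A. Borovik, J. Burdges and G. Cherlin, Involutions in groups of finite Morley rank of degenerate type, \emph{Selecta Math.} 13 (2007).

\bibitem{bingo} A. Borovik and A. Deloro, Rank 3 bingo, \emph{J. Symb. Log.} 81 (2016).

\bibitem{bd} A. Borovik and A. Deloro, Binding groups, permutation groups and modules of finite Morley rank, arXiv:1909.02813.

\bibitem{bn} A. Borovik and A. Nesin, \emph{Groups of Finite Morley Rank}, Oxford Univ. Press, 1994.

\bibitem{bcgen} J. Burdges and G. Cherlin, A generation theorem for groups of finite Morley rank, \emph{J. Math. Log.} 8 (2008).

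\bibitem{bc} J. Burdges and G. Cherlin, Semisimple torsion in groups of finite Morley rank, \emph{J. Math. Log.} 9 (2009).

\bibitem{cherlin} G. Cherlin, Good tori in groups of finite Morley rank, \emph{J. Group Theory} 8 (2005).

\bibitem{cr} G. Cherlin and J. Reineke, Categoricity and stability of commutative rings, \emph{Ann. Math. Logic} 9 (1976).

\bibitem{deloro} A. Deloro, Actions of groups of finite Morley rank on small abelian groups, \emph{Bull. Symb. Log.} 15 (2009).

\bibitem{dw} A. Deloro and F. O. Wagner, Endogenies and linearisation, arXiv:2412.13316.

\bibitem{frecon} O. Fr\'econ, Simple groups of Morley rank 3 are algebraic, \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{hw} E. Hrushovski and F. Wagner, Counting and dimensions, in \emph{Model Theory with Applications to Algebra and Analysis}, vol. 2, London Math. Soc. Lecture Note Ser. 350, Cambridge Univ. Press, 2008.

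\bibitem{kr} U. Karhum\"aki and N. Ramsey, The Borovik--Cherlin conjecture holds in ACF, arXiv:2609.02198.

\bibitem{lw} J. Loveys and F. Wagner, Le Canada semi-dry, \emph{Proc. Amer. Math. Soc.} 118 (1993).

\bibitem{meshulam} R. Meshulam, An uncertainty inequality for groups of order $pq$, \emph{European J. Combin.} 13 (1992).

\bibitem{mustafin} Y. Mustafin, Structure des groupes lin\'eaires d\'efinissables dans un corps de rang de Morley fini, \emph{J. Algebra} 281 (2004).

\bibitem{poizat} B. Poizat, Quelques modestes remarques \`a propos d'une cons\'equence inattendue d'un r\'esultat surprenant de Monsieur Frank Olaf Wagner, \emph{J. Symb. Log.} 66 (2001).

\bibitem{stable} B. Poizat, \emph{Stable Groups}, Math. Surveys Monogr. 87, Amer. Math. Soc., 2001.

\bibitem{pw} B. Poizat and F. Wagner, Liftez les Sylows! Une suite \`a ``Sous-groupes p\'eriodiques d'un groupe stable'', \emph{J. Symb. Log.} 65 (2000).

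\bibitem{wagner} F. O. Wagner, Bad fields in positive characteristic, \emph{Bull. London Math. Soc.} 35 (2003).

\end{thebibliography}

\end{document}
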